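\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\FR}{\mathrm{FR}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\PS}{\mathrm{P}\Sigma}
\newcommand{\PAut}{\Sigma\mathrm{PAut}}
\newcommand{\POut}{\Sigma\mathrm{POut}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Dir}{\mathrm{Dir}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\st}{\mathrm{st}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
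\newtheorem*{teoC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{ej}[teo]{Example}
\theoremstyle{remark}
\newtheorem*{nota}{Remark}

\title{$\ell^2$-Betti numbers of automorphism groups of right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute all the $\ell^2$-Betti numbers of $\Out(A_\G)$, of $\Aut(A_\G)$ and of their pure symmetric subgroups, for every right-angled Artin group $A_\G$. Their generating polynomial is an explicit product over the separators of the graph $\G$. The main step is the computation for Fouxe-Rabinovitch groups of free products of right-angled Artin groups, where a weight argument makes the equivariant spectral sequence collapse. In general the $\ell^2$-Betti numbers occupy several degrees and are not determined by the Euler characteristic.
\end{abstract}

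\maketitle

\section{Introduction}

The outer automorphism groups of right-angled Artin groups (RAAGs) include both $\GL_n(\Z)$ and $\Out(F_n)$, and a basic problem is to read their homological invariants from the defining graph $\G$. This has been most successful for the group $\PAut(A_\G)$ of automorphisms that preserve the conjugacy class of every vertex, and for its image $\POut(A_\G)$ in $\Out(A_\G)$. The latter acts with free abelian stabilizers on a contractible complex, built in \cite{MM} for free groups and in \cite{AM} for all RAAGs.

That action gives the integral cohomology groups, computed by Jensen, McCammond and Meier \cite{JMM06} for free groups and by Ardaiz-Gale \cite{Ar} in general. It also gives $\ell^2$-invariants. McCammond and Meier \cite{McCM} proved that the $\ell^2$-Betti numbers of $\POut(F_n)$ vanish outside degree $n-2$, and \cite[Theorem D]{AM} expresses those of $\POut(A_\G)$ through the homology of the Whitehead poset.

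Much less is known about the whole automorphism group. Escart\'in-Ferrer \cite{Es} determined the first $\ell^2$-Betti number of $\Aut(A_\G)$ and $\Out(A_\G)$. Gaboriau and No\^us \cite{GN} proved that $b^{(2)}_{2n-3}(\Out(F_n))>0$ and asked whether the other $\ell^2$-Betti numbers of $\Out(F_n)$ vanish.

In this paper we compute the $\ell^2$-Betti numbers of all these groups in every degree. For a group $G$ put
$$P(G)=\sum_i b_i^{(2)}(G)\,z^i,\qquad \overline G=G/Z(G).$$
Davis and Leary \cite{DL} showed that $P(A_\G)=\sum_i\dim\widetilde H_{i-1}(L;\Q)z^i$, where $L$ is the flag complex of $\G$. Our formulas are written in terms of these polynomials.

We identify a set of vertices with the subgraph it induces. For $\La\subseteq\G$, let $\La^\perp$ be the set of vertices $v$ with $\La\subseteq\lk(v)$. A component $K$ of $\G-\La$ is {\sl full} if every vertex of $\La$ has a neighbour in $K$, and then we put $\Theta_K=K\cap\La^\perp$. We call $\La$ a {\sl separator} if $\La^\perp\neq\emptyset$ and there are at least two full components; $\La=\emptyset$ is allowed. We will need two conditions on $\G$.
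\begin{itemize}
\item[(I)] There are no vertices $u,v$ with $\st(v)\subsetneq\st(u)$.
\item[(II)] For every separator and every full component $K$, a vertex of $\Theta_K$ that is adjacent to all the other vertices of $\Theta_K$ is adjacent to all the other vertices of $K$.
\end{itemize}

A vertex $v$ is {\sl free} if $\lk(v)\subseteq\lk(u)$ for some vertex $u\neq v$. A {\sl twin class} is a maximal set of vertices with the same star. For a separator $\La$, let $r$ be the number of full components that consist of a single free vertex. Among the other full components, let $K_1,\dots,K_k$ be those that meet $\La^\perp$, and let $l$ be the number of those that do not. With $\Theta_i=\Theta_{K_i}$ we have
$$A_{\La^\perp}=A_{\Theta_1}*\cdots*A_{\Theta_k}*F_r .$$

The {\sl Fouxe-Rabinovitch group} $\FR(G_1,\dots,G_k;r)$ consists of the outer automorphisms of $G_1*\cdots*G_k*F_r$ that restrict to a conjugation on each $G_i$. Finally, $\Aut^0(A_\G)$ and $\Out^0(A_\G)$ are the subgroups generated by inversions, transvections and partial conjugations. They have finite index \cite{La}, so passing to them only multiplies $P$ by the index.

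\begin{teoA}
If (I) or (II) fails, then $P(\Out^0(A_\G))=0$. Otherwise
$$P(\Out^0(A_\G))=\prod_C P(\GL_{|C|}(\Z))\cdot\prod_\La P_\La ,$$
where $C$ ranges over the twin classes of non-free vertices, $\La$ ranges over the separators, and
$$P_\La=\begin{cases}P(A_{\La^\perp})^{l}\;P\big(\FR(A_{\Theta_1},\dots,A_{\Theta_k};r)\big)&\text{if }k+r\geq2,\\[2pt]
P(A_{\La^\perp})^{l-1}\,P(\overline{A_{\La^\perp}})&\text{if }k+r=1.\end{cases}$$
In all cases $P(\Aut^0(A_\G))=P(\overline{A_\G})\,P(\Out^0(A_\G))$.
\end{teoA}

\begin{teoB}
If (II) fails, then $P(\POut(A_\G))=0$. Otherwise
$$P(\POut(A_\G))=\prod_\La\Big(P(A_{\La^\perp})^{m(\La)-2}\prod_K P(\overline{A_{\Theta_K}})\Big),$$
where $\La$ ranges over the separators and $K$ over the $m(\La)$ full components of $\G-\La$. In all cases $P(\PAut(A_\G))=P(\overline{A_\G})\,P(\POut(A_\G))$.
\end{teoB}

The polynomial $P(\GL_m(\Z))$ is $1/2$ for $m=1$, $z/24$ for $m=2$ and $0$ for $m\geq3$ (see \cite{GN}). The remaining factors in Theorem A are given by the next result.

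A {\sl pattern of type $(k,r)$} is a finite connected bipartite graph $\Pi$, possibly with multiple edges. It has black vertices $1,\dots,k$, and each white vertex $y$ carries an integer $g_y\geq0$. Writing $s_i$ and $s_y$ for the valences, we require $\mathrm{rk}\,\pi_1(\Pi)+\sum g_y=r$ and $(g_y,s_y)\neq(0,1)$. Automorphisms of $\Pi$ fix the black vertices and preserve the $g_y$. There are finitely many patterns of each type.

Let $\PS(n,k)\leq\Out(F_n)$ be the {\sl partially symmetric} group, which fixes the conjugacy classes of the first $k$ basis elements. Put $\beta_{g,s}=|\chi(\PS(g+s,s))|$. This rational number is a finite sum over graphs (Appendix \ref{app}).

\begin{teoC}
Let $G_1,\dots,G_k$ be non-trivial RAAGs, with $k\geq1$ and $k+r\geq2$. Then
$$P\big(\FR(G_1,\dots,G_k;r)\big)=\prod_{i}P(\overline{G_i})\cdot\sum_\Pi\frac1{|\Aut\,\Pi|}\prod_{i}P(G_i)^{s_i-1}\prod_y\beta_{g_y,s_y}z^{2g_y+s_y-2},$$
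where $\Pi$ ranges over the patterns of type $(k,r)$ and $0^0=1$. For $r=0$ the sum equals $P(G_1*\cdots*G_k)^{k-2}$. For $k=0$ and $r\geq 2$ we have $P(\Out(F_r))=|\chi(\Out(F_r))|\,z^{2r-3}$.
\end{teoC}

The last sentence is the statement asked about in \cite{GN}. It is one of the inputs to Theorem A, so we include a proof. The main difficulty for general graphs is of another kind. The $\ell^2$-Betti numbers lie in many degrees, so vanishing results and Euler characteristics do not determine them, and one has to show that the differentials of several spectral sequences vanish. Example \ref{ej:pent} has Euler characteristic zero and three non-zero $\ell^2$-Betti numbers. Setting $z=-1$ in Theorem A gives the rational Euler characteristic of $\Out(A_\G)$ for every $\G$.

Several ideas in the proof come from earlier work. Discarding cells with infinite abelian stabilizers is the method of \cite{DL,McCM}. Our subnormal series is an explicit version of the one of Day and Wade \cite{DW}. The weight argument is the Adams operation trick from higher Hochschild homology \cite{Pi}. Proposition \ref{prop:conn} adapts to marked graphs the external vertex arguments for the commutative graph complex (see \cite{Wi}); the connectivity question behind it was raised in \cite{BG} and studied in \cite{Br}.

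Section \ref{sec:ext} contains an extension formula for $\ell^2$-Betti numbers. Section \ref{sec:sphere} treats the partially symmetric groups. In Section \ref{sec:FR} we prove Theorem C. In Section \ref{sec:series} we build the subnormal series indexed by separators, and in Section \ref{sec:main} we deduce Theorems A and B.

\section{$\ell^2$-Betti numbers and extensions}\label{sec:ext}

Chain complexes are bounded below and have rational coefficients, and $\FP_\infty$ means $\FP_\infty$ over $\Q$. The groups $\Aut(A_\G)$ and $\Out(A_\G)$ are residually finite \cite{Mi}, hence so are their subgroups.

\begin{defi}[$\ell^2$-polynomial of a complex]
Let $E$ be a complex of $\Q G$-modules and $\N G$ the group von Neumann algebra. We put
$$b_i(G;E)=\dim_{\N G}H_i(G;E\otimes_\Q\N G),\qquad P(G;E)=\sum_i b_i(G;E)z^i .$$
\end{defi}

We use the following standard facts \cite[Chapters 6 and 7]{Lu}. The numbers $b_i(G;E)$ are invariant under quasi-isomorphism, additive under direct sums and subadditive under finite filtrations. They vanish for $i<d$ if $H_i(E)=0$ for $i<d$. We have $P(G;\Ind_H^GE)=P(H;E)$, and $P(H;E)=[G:H]P(G;E)$ for $H$ of finite index. The K\"unneth formula holds for direct products. Infinite virtually abelian groups have $P=0$, and so does any group having a normal subgroup with $P=0$.

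We also need a theorem of Boschheidgen and Jaikin-Zapirain \cite{BJ}. If $Q$ is sofic, $E$ is a complex of finitely generated projective $\Q Q$-modules and $V$ is a finite-dimensional representation of $Q$, then $P(Q;E\otimes V)=\dim V\cdot P(Q;E)$.

\begin{lem}\label{lem:ext}
Let $1\to N\to G\to Q\to1$ be exact, with $G$ and $Q$ residually finite and $N$ of type $\FP_\infty$. Let $E$ be a complex of finitely generated projective $\Q Q$-modules with $P(Q;E)=\beta z^d$ for some $\beta\geq0$. Then $P(G;E)=\beta z^dP(N)$.
\end{lem}

\begin{proof}
Let $(G_j)$ be a descending chain of finite index normal subgroups of $G$ with trivial intersection. Put $N_j=N\cap G_j$ and $Q_j=G_j/N_j\leq Q$. Since $N$ is $\FP_\infty$, the complex $E$ is quasi-isomorphic over $\Q G$ to a complex of finitely generated free modules. The group $G/N_j$ contains $Q_j$ with finite index, so it is residually finite. The approximation theorem \cite[Theorem 13.3]{Lu} gives
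$$b_i(G;E)=\lim_j\ \dim H_i\big(G;E\otimes\N(G/N_j)\big)=\lim_j\frac{\dim_{\N Q_j}H_i(G_j;E\otimes\N Q_j)}{[G:G_j]} .$$

The Lyndon-Hochschild-Serre spectral sequence for the last homology group has
$$E^2_{p,q}=H_p\big(Q_j;E\otimes H_q(N_j;\Q)\otimes\N Q_j\big).$$
By \cite{BJ}, this module has dimension $[Q:Q_j]\,b_p(Q;E)\dim H_q(N_j;\Q)$. Only the column $p=d$ has non-zero dimension. So the $j$-th term of the limit is $\beta\dim H_{i-d}(N_j;\Q)/[N:N_j]$, which tends to $\beta\, b^{(2)}_{i-d}(N)$.
\end{proof}

\begin{defi}[Multiplicative group]
A residually finite group $Q$ of type $\FP_\infty$ is {\sl multiplicative} if $P(G)=P(N)P(Q)$ for every extension $1\to N\to G\to Q\to 1$ with $G$ residually finite and $N$ of type $\FP_\infty$.
\end{defi}

By Lemma \ref{lem:ext}, such a $Q$ is multiplicative whenever $P(Q)$ is zero or a monomial. Applying this to an abelian group gives the next statement.

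\begin{lem}\label{lem:acyclic}
Let $G$ be residually finite and $N\trianglelefteq G$ of type $\FP_\infty$. If $G/N$ has an infinite finitely generated abelian normal subgroup, then $P(G)=0$.
\end{lem}

\begin{proof}
The preimage of that subgroup is normal in $G$ and has $P=0$.
\end{proof}

For a RAAG $A$, let $X_A$ be the realization of the poset of cosets of the subgroups generated by cliques, the empty clique included. It is contractible \cite{CD} and its stabilizers are free abelian. It has a strict fundamental domain, which is the cone on the flag complex $L$. Let $X_A^+$ be the set of points with non-trivial stabilizer, and let $\Sigma_A=\mathrm{Cone}(L)/L$. Then
\begin{equation}\label{eq:davis}
X_A/X_A^+=A_+\wedge\Sigma_A .
\end{equation}
The reduced Poincar\'e polynomial of $\Sigma_A$ is $P(A)$. If $A\neq1$, then $\Sigma_A$ is a suspension.

\begin{lem}\label{lem:raag}
Every RAAG $A$ is multiplicative.
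\end{lem}

\begin{proof}
Let $G$ be an extension of $A$ by $N$ as in the definition. By Lemma \ref{lem:acyclic}, every cell of $X_A^+$ has a stabilizer in $G$ with $P=0$. Hence \eqref{eq:davis} gives $P(G)=P(G;\Ind_N^G\widetilde C_*(\Sigma_A))=P(N)P(A)$.
\end{proof}

\section{The sphere complex and partially symmetric groups}\label{sec:sphere}

\subsection{Sphere systems}

\begin{defi}[Systems and pieces]
Let $M_{g,s}$ be the connected sum of $S^3$ and $g$ copies of $S^1\times S^2$, with $s$ open balls removed. We call $g$ its {\sl genus}. A {\sl system} in $M=M_{g,s}$ is a possibly empty set of isotopy classes of disjoint spheres, none of which bounds a ball or is parallel to the boundary. Cutting along a system gives its {\sl pieces}. The system is {\sl complete} if all the pieces have genus zero.

Let $D(M)$ be the augmented chain complex of the simplicial complex of systems, graded by the number of spheres. Let $K(M)$ be its quotient by the incomplete systems.
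\end{defi}

We will use the following facts.
\begin{itemize}
\item[(S1)] The systems containing a system $\sigma$ correspond to the choices of a system in each piece of $\sigma$ \cite{Ha}.
\item[(S2)] If $g\geq1$, then $D(M_{g,s})$ is acyclic \cite[Theorem 2.1]{Ha}.
\item[(S3)] If $s\geq3$, a sphere in $M_{0,s}$ is determined by the partition of the boundary components that it induces. The homology of $D(M_{0,s})=K(M_{0,s})$ is concentrated in degree $s-3$ \cite{Vo}.
\item[(S4)] Non-empty systems in $M_{n,0}$ correspond to free splittings of $F_n$. Complete systems in $M_{n,0}$ and $M_{n,1}$ correspond to marked graphs and to marked graphs with a base point \cite{Ha}.
\end{itemize}

We also need Levitt's description of stabilizers \cite[Lemma 4.1 and Proposition 4.2]{Le}. Take a minimal splitting with trivial edge groups of a group that is not cyclic. The outer automorphisms that preserve it and act trivially on the quotient graph form a direct product over the vertices. The factor of a vertex with group $H$ and valence $s$ is an extension of $\Out(H)$ by the group of twists $H^s/Z(H)$. For $H=F_a$ we denote this factor by $\cG_{a,s}$.

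\begin{prop}\label{prop:conn}
If $g,s\geq1$, then $H_e(K(M_{g,s}))=0$ for $e<2g-2+s$. If $n\geq2$, then $H_e(K(M_{n,0}))=0$ for $e<2n-1$.
\end{prop}

\begin{proof}
Let $M=M_{g,s}$ with $s\geq1$, and fix a boundary component $\partial_0$. For a complete system $\sigma$, let $B$ be the piece containing $\partial_0$. Take the dual graph of $\sigma$, with a half-edge added for every other boundary component of $M$, and delete the vertex $B$. We call the components of what remains the {\sl lobes} of $\sigma$.

The differential of $K(M)$ contracts edges that are not loops, and this never decreases the number of lobes. So the systems with at least two lobes span a subcomplex $K'(M)$.

\smallskip\noindent\textbf{Step 1:} $K'(M)$ is acyclic if $g\geq1$. We use induction on $2g+s$.

Let $\sigma$ have at least two lobes. By (S3), for each lobe there is a unique sphere in $B$ that separates the boundary components of $B$ belonging to that lobe from the others. It is parallel to the boundary of $B$ if the lobe has only one such component. Discard the spheres parallel to the boundary of $M$. The rest form a system $\lambda(\sigma)$ compatible with $\sigma$. It cuts $M$ into a genus zero piece containing $\partial_0$ and pieces $M_1,\dots,M_q$.

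A contraction either increases the number of lobes or preserves $\lambda(\sigma)$. If we filter by the number of lobes, the graded complex is therefore a direct sum over the possible $\lambda$.

Fix $\lambda$, and take the sphere $S_j\in\lambda$ that bounds $M_j$ as the distinguished boundary component of $M_j$. A system with $\lambda(\sigma)=\lambda$ is obtained by choosing, independently for each $j$, one of the following:
\begin{itemize}
\item the sphere $S_j$ together with any complete system in $M_j$;
\item a complete system in $M_j$ with exactly one lobe, without $S_j$.
\end{itemize}
Hence the summand of $\lambda$ is the tensor product of the mapping cones of the projections $K(M_j)\to K(M_j)/K'(M_j)$. Some $M_j$ has positive genus, and it has a smaller value of $2g+s$. By induction its cone is acyclic, and so is the tensor product.

\smallskip\noindent\textbf{Step 2:} The first claim, by induction on $g$. By Step 1 we may work with $K(M)/K'(M)$, which is spanned by the systems with one lobe.

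If the lobe is a loop, then $(g,s)=(1,1)$ and $e=1$, as required. Otherwise $B$ is bounded by $\partial_0$ and $t\geq2$ spheres, and its complement is a copy of $M_{g',s'}$ with $g'=g-t+1$ and $s'=s+t-1$. Contracting an edge at $B$ increases $t$. So, filtering by $t$, we get a direct sum of complexes $K(M_{g',s'})$ shifted by $t$. By induction, or by (S3) if $g'=0$, these have no homology below degree
$$t+(2g'-3+s')=2g-2+s .$$

\smallskip\noindent\textbf{Step 3:} The closed case. By (S4), a generator of $K(M_{n,0})$ is a free minimal $F_n$-tree $T$ without vertices of valence two. A generator of $K(M_{n,1})$ is such a tree with a chosen vertex or midpoint of an edge. Forgetting the base point gives a chain map $K(M_{n,1})\to K(M_{n,0})$, which kills the generators based at a midpoint.

Filter both sides by the number of edges of $T/F_n$. On the graded summand of $T$ the map is, up to shift, the augmentation $C_*(T)\to\Q$. Since $T$ is a tree, the map is a quasi-isomorphism, and Step 2 applies.
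\end{proof}

\subsection{Computing $P(\PS(n,k))$}

Put $d(n,0)=2n-3$, and $d(n,k)=2n-2-k$ for $k\geq1$. For $n\geq2$ this is the virtual cohomological dimension of $\PS(n,k)$ \cite{CV,BCV}. The case $k=n$ of the next theorem is the result of \cite{McCM}.

\begin{teo}\label{teo:partial}
For $n\geq2$ and $0\leq k\leq n$ we have $P(\PS(n,k))=|\chi(\PS(n,k))|\,z^{d(n,k)}$.
\end{teo}

\begin{proof}
Put $G=\PS(n,k)$ and $d=d(n,k)$, and let $x_1,\dots,x_k$ be the distinguished basis elements. It suffices to prove that $b_i^{(2)}(G)=0$ for $i<d$. We use induction on $n$.

Let $\cG_{a,s}^\kappa$ be the preimage of $\PS(a,\kappa)$ in $\cG_{a,s}$. We claim that
\begin{equation}\label{eq:ind}
b_i^{(2)}(\cG_{a,s}^\kappa)=0\quad\text{for }i<d(a,\kappa)+s,\qquad\text{whenever }1\leq a<n .
\end{equation}
For $a=1$ we have $d(1,\kappa)=-1$ and the group is virtually $\Z^{s-1}$. For $a\geq2$ it is an extension of $\PS(a,\kappa)$ by $F_a^s$, and the induction hypothesis and Lemma \ref{lem:ext} apply.

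We now build a complex $E$ generated by pairs $(\sigma,I)$. Here $\sigma$ is a non-empty system in $M_{n,0}$, and $I$ is a non-empty set of pieces of positive genus, which we call {\sl marked}.

\smallskip\noindent\textbf{Case $k\geq1$.} The systems in which $x_1,\dots,x_k$ are elliptic form a contractible complex \cite[Theorem C]{BG}. Let $E$ be its chain complex, and mark the pieces whose fundamental group contains a conjugate of some $x_i$. Then $P(G)=P(G;E)$.

\smallskip\noindent\textbf{Case $k=0$.} Let $S$ be the contractible complex of all systems, and $S^\infty$ the subcomplex of incomplete ones. By Proposition \ref{prop:conn}, $H_i(S,S^\infty)=0$ for $i\leq2n-3$. So it suffices to show that $b_i(G;C_*(S^\infty))=0$ for $i<d$.

To each simplex $\sigma$ of $S^\infty$ assign the full simplex on its pieces of positive genus. Passing to a face of $\sigma$ induces a simplicial map between these simplices. Taking oriented chains gives a double complex, whose total complex $E$ is quasi-isomorphic to $C_*(S^\infty)$. It is generated by all the pairs $(\sigma,I)$, with $(\sigma,I)$ in degree $|\sigma|+|I|-2$.

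\smallskip
In both cases we must show that $b_i(G;E)=0$ for $i<d$. Filter $E$ first by $|I|$, and then by the sum of $3a-3+s$ over the marked pieces $M_{a,s}$. This sum increases when a sphere adjacent to a marked piece is deleted. So the graded differential only deletes spheres that are not adjacent to marked pieces.

Let $\sigma_0\neq\emptyset$ be the set of spheres of $\sigma$ adjacent to marked pieces, and put $p=|I|$. By (S1), the graded complex is a direct sum over the pairs $(\sigma_0,I)$. The summand of $(\sigma_0,I)$ is the tensor product of the complexes $D(M')$, for $M'$ an unmarked piece of $\sigma_0$. It is shifted by $|\sigma_0|-1+\varepsilon$, where $\varepsilon=p-1$ if $k=0$ and $\varepsilon=0$ otherwise.

By (S2), this summand is acyclic unless all the unmarked pieces have genus zero, say $M_{0,t_1},\dots,M_{0,t_m}$. By (S3), its homology then lies in degree
\begin{equation}\label{eq:deg1}
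|\sigma_0|-1+\varepsilon+\sum_j(t_j-3).
\end{equation}
Let $M_{a_i,s_i}$ be the marked pieces and $\rho=|\sigma_0|-p-m+1$ the rank of the dual graph of $\sigma_0$, so that $n=\rho+\sum a_i$. We have $p+\rho\geq2$. Otherwise the dual graph would be a tree with an unmarked leaf, and the corresponding sphere would bound a ball. In particular $a_i<n$ for all $i$.

The classes of $x_1,\dots,x_k$ that lie in the $i$-th marked piece are represented by part of a basis of its fundamental group, by the Kurosh subgroup theorem. Let $\kappa_i$ be their number. The stabilizer of $(\sigma_0,I)$ has a finite index subgroup $\prod_i\cG^{\kappa_i}_{a_i,s_i}$, which acts trivially on the summand by (S3). By \eqref{eq:ind}, this subgroup has no $\ell^2$-Betti numbers below degree
\begin{equation}\label{eq:deg2}
\sum_i(2a_i-3+s_i)+\varepsilon',
\end{equation}
where $\varepsilon'=0$ if $k=0$ and $\varepsilon'=p-k$ otherwise. Since $\sum s_i+\sum t_j=2|\sigma_0|$, the sum of \eqref{eq:deg1} and \eqref{eq:deg2} is
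$$2(n-\rho)+3(\rho-1)-1+\varepsilon+\varepsilon'=d+(p+\rho-2)\geq d .$$
So no summand contributes below degree $d$.
\end{proof}

\section{Computing $P(\FR(G_1,\dots,G_k;r))$}\label{sec:FR}

In this section $G_1,\dots,G_k$ are non-trivial RAAGs, with $k\geq1$ and $k+r\geq2$. Put $G=G_1*\cdots*G_k*F_r$ and $Q=\FR(G_1,\dots,G_k;r)$. We prove Theorem C together with the fact that $Q$ is multiplicative. For that purpose we fix an extension
$$1\to N\to\widetilde Q\to Q\to1$$
with $\widetilde Q$ residually finite and $N$ of type $\FP_\infty$. The group $\widetilde Q$ acts through $Q$ on all the complexes below.

\subsection{A complex with virtually abelian stabilizers}

\begin{defi}[Grushko trees and allowed forests]
A {\sl Grushko tree} is a minimal $G$-tree $T$ with trivial edge stabilizers and no vertices of valence two, whose non-trivial vertex stabilizers are exactly the conjugates of the $G_i$. The corresponding vertices of $T$ and of $T/G$ are called {\sl black}. An {\sl allowed forest} is a set $F$ of edges of $T/G$ that contains no cycle and no path between two black vertices.
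\end{defi}

The spine of the outer space of the free product is contractible \cite{GL}. It is a cube complex with one cube of dimension $|F|$ for each pair $(T,F)$. The codimension one faces of this cube are $(T,F-e)$ and $(T/e,F/e)$, for $e\in F$.

Let $s_i(T)$ be the valence of the $i$-th black vertex of $T/G$. By Levitt's description, the stabilizer of $T$ in $Q$ contains the group of twists $\prod_iG_i^{s_i(T)}/Z(G_i)$ with finite index. There are finitely many orbits of cubes, so $Q$ is of type $\FP_\infty$.

Let $\Dir_i(T)$ be the set of edges of $T$ issuing from the vertex fixed by $G_i$. It is a free $G_i$-set with $s_i(T)$ orbits. Let $X_i$ and $\Sigma_i$ be the spaces in \eqref{eq:davis} for the RAAG $\overline{G_i}$, and put
$$Y(T)=\prod_i\Map_{G_i}(\Dir_i(T),X_i)\cong\prod_iX_i^{s_i(T)} .$$
A collapse induces an equivariant surjection $\Dir_i(T/e)\to\Dir_i(T)$, which sends an edge to the first edge of the geodesic leading to it in $T$. So it induces a map $Y(T)\to Y(T/e)$.

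An element of $Q$ has a representative that is the identity on $G_i$. This representative is unique up to conjugation by $Z(G_i)$, which acts trivially on $X_i$. Hence $Q$ acts on the disjoint union of the $Y(T)$, compatibly with collapses.

The stabilizer of a point of $Y(T)$ is finitely generated and virtually abelian. Let $Y^+(T)$ be the set of points with infinite stabilizer. Call $T$ {\sl thin} if $s_i(T)=1$ for every $i$ with $Z(G_i)\neq1$. If $T$ is not thin, then $Y^+(T)=Y(T)$. If $T$ is thin, then \eqref{eq:davis} gives
\begin{equation}\label{eq:Z}
Y(T)/Y^+(T)=\Big(\prod_i\Map_{G_i}(\Dir_i(T),\overline{G_i})\Big)_+\wedge\ \bigwedge_i\Sigma_i^{\wedge s_i(T)} .
\end{equation}
We call an element of the first factor a {\sl framing} of $T$. The group of twists acts simply transitively on the framings. The copies of $\Sigma_i$ are indexed by $\Dir_i(T)/G_i$. The group $Q$ acts on them only by relabelling, and the collapse maps act on them only by repeating coordinates.

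\begin{defi}[The complex $E$]
Let $E$ be the total complex of
$$\bigoplus_{(T,F)}\widetilde C_*\big(Y(T)/Y^+(T)\big).$$
Here we take singular chains, the summand of $(T,F)$ is shifted by $|F|$, and the face maps are the identity for $(T,F-e)$ and the collapse map for $(T/e,F/e)$.
\end{defi}

\begin{lem}\label{lem:E}
$P(\widetilde Q)=P(\widetilde Q;E)$.
\end{lem}

\begin{proof}
Define $C$ and $C^+$ in the same way from the chains of $Y(T)$ and of $Y^+(T)$. Then $E$ is quasi-isomorphic to $C/C^+$. The spaces $Y(T)$ and the spine are contractible, so $C$ is quasi-isomorphic to $\Q$.

Filter $C^+$ by $|F|$ and then by the skeleta of $Y^+(T)$. The graded pieces are induced from cell stabilizers. In $\widetilde Q$ these are virtually extensions of an infinite abelian group by $N$. Hence $P(\widetilde Q;C^+)=0$ by Lemma \ref{lem:acyclic}.
\end{proof}

\subsection{The weight filtration}

\begin{defi}[Weight]
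The {\sl weight} of $T$ is $w(T)=\sum_is_i(T)$. Collapsing an edge $e$ increases the weight if $e$ has a black endpoint, and preserves it otherwise. So the trees of weight at least $w$ span a subcomplex of $E$. We denote the graded pieces of this finite filtration by $E_w$.
\end{defi}

To describe $E_w$ we use graphs with hairs. Consider the connected graphs of rank $g$ with $s\geq1$ labelled leaves, all of whose other vertices have valence at least three. The edges at the leaves are the {\sl hairs}. The group $\cG_{g,s}$ is the group of self-homotopy equivalences of such a graph relative to the leaves, and it acts on the marked graphs of this kind.

Let $B_{g,s}$ be the complex generated by the pairs (marked graph, allowed forest), with the leaves playing the role of black vertices. Its differential is the cubical one, except that the terms in which a hair is collapsed are omitted. There are finitely many orbits of generators, with finite stabilizers. So $B_{g,s}$ is a bounded complex of finitely generated projective $\Q\cG_{g,s}$-modules.

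Call a pattern $\Pi$ {\sl thin} if $s_i=1$ whenever $Z(G_i)\neq1$, and put
$$B_\Pi=\bigotimes_yB_{g_y,s_y},\qquad \Sigma_\Pi=\bigwedge_i\Sigma_i^{\wedge s_i},\qquad H_\Pi^0=\prod_y\cG_{g_y,s_y}.$$

\begin{lem}\label{lem:graded}
We have $E_w\cong\bigoplus_\Pi\Ind_{H_\Pi}^Q\big(B_\Pi\otimes\widetilde C_*(\Sigma_\Pi)\big)$, where $\Pi$ ranges over the thin patterns of type $(k,r)$ with $w$ edges. The group $H_\Pi$ is an extension of $\Aut\,\Pi$ by $H^0_\Pi$, and $H^0_\Pi$ acts trivially on $\Sigma_\Pi$.
\end{lem}

\begin{proof}
Given $T$, collapse all the edges with no black endpoint and subdivide those with two. This gives a splitting $T^\flat$ of $G$. Its quotient graph is a pattern $\Pi$, with $g_y$ the rank of the group at the white vertex $y$. The trees $T$ and $T^\flat$ have the same sets $\Dir_i$, hence the same framings. The differential of $E_w$ preserves $T^\flat$ and the framing, so $E_w$ is a direct sum over framed splittings.

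An isomorphism of patterns lifts to an isomorphism of graphs of groups that is the identity on the $G_i$. Hence the $Q$-orbits of framed splittings correspond to the patterns, and the stabilizer $H_\Pi$ of one of them maps onto $\Aut\,\Pi$. By Levitt's description, the elements of $Q$ that preserve $T^\flat$ and act trivially on $\Pi$ form the direct product of the group of twists at the black vertices and $H^0_\Pi$. Those that also fix the framing form $H_\Pi^0$.

Finally, a tree $T$ with given $T^\flat$ is a choice of a marked graph with hairs for each white vertex. A forest in $T/G$ is allowed if and only if it is allowed in each of these graphs. This identifies the summand with $B_\Pi\otimes\widetilde C_*(\Sigma_\Pi)$.
\end{proof}

\begin{lem}\label{lem:collapse}
$P(\widetilde Q;E)=\sum_wP(\widetilde Q;E_w)$.
\end{lem}

\begin{proof}
Let $c$ be the number of indices $i$ with $Z(G_i)\neq1$. For every other index, $\Sigma_i$ is a suspension. So it has a pointed self-map that induces multiplication by $2$ on reduced homology.

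Apply this map to every copy of $\Sigma_i$ in \eqref{eq:Z}. The result commutes with relabelling and with repeating coordinates. It therefore defines a $Q$-equivariant chain map $\psi\colon E\to E$ that preserves the weight filtration.

In the decomposition of Lemma \ref{lem:graded}, $\psi$ acts only on $\widetilde C_*(\Sigma_\Pi)$, and it induces multiplication by $2^{w-c}$ on the homology of this complex. The group $H_\Pi$ acts on $\widetilde C_*(\Sigma_\Pi)$ through a finite quotient and the coefficients are rational. Hence $\psi$ is equivariantly homotopic to $2^{w-c}$ on $E_w$.

So $\psi$ acts on the spectral sequence of the filtration, which converges to $H_*(\widetilde Q;E\otimes\N\widetilde Q)$, and it acts by the scalar $2^{w-c}$ on the column of weight $w$. The differentials commute with $\psi$ and change the weight. Therefore they vanish.
\end{proof}

\begin{prop}\label{prop:FR}
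Theorem C holds, and the groups that appear in it are multiplicative.
\end{prop}

\begin{proof}
For $k=0$ both claims follow from Theorem \ref{teo:partial} and Lemma \ref{lem:ext}. Let $k\geq1$, and let $\widetilde H^0_\Pi$ be the preimage of $H^0_\Pi$ in $\widetilde Q$. The three previous lemmas give
\begin{equation}\label{eq:sum}
P(\widetilde Q)=\sum_{\Pi\text{ thin}}\frac{P(\widetilde H^0_\Pi;B_\Pi)}{|\Aut\,\Pi|}\prod_iP(\overline{G_i})^{s_i}.
\end{equation}

First apply this with $N=1$, $k=s$, $r=g$ and every $G_i=\Z$, so that $Q=\PS(g+s,s)$. The only thin pattern has a single white vertex, and it has no non-trivial automorphisms. By Theorem \ref{teo:partial},
$$P(\cG_{g,s};B_{g,s})=P(\PS(g+s,s))=\beta_{g,s}z^{2g+s-2}.$$

Now return to the general case. By the K\"unneth formula, $P(H^0_\Pi;B_\Pi)$ is zero or a monomial. So Lemma \ref{lem:ext} gives
$$P(\widetilde H^0_\Pi;B_\Pi)=P(N)\prod_y\beta_{g_y,s_y}z^{2g_y+s_y-2}.$$
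Moreover, $P(G_i)$ is $0$ if $Z(G_i)\neq1$ and is $P(\overline{G_i})$ otherwise. Hence \eqref{eq:sum} is $P(N)$ times the expression in Theorem C. Taking $N=1$ proves the formula, and then the general case shows that $Q$ is multiplicative.

It remains to evaluate the sum for $r=0$. As a polynomial in $z$ and variables $p_i$ standing for the $P(G_i)$, it is homogeneous of degree $k-2$. By \cite{JMM07} we have $\chi(Q)=\chi(G)^{k-2}\prod_i\chi(\overline{G_i})$. Since centreless RAAGs have infinitely many different Euler characteristics, the value of the sum at $z=-1$ is the polynomial $(\sum p_i-(k-1))^{k-2}$. So the sum is $(\sum P(G_i)+(k-1)z)^{k-2}=P(G)^{k-2}$.
\end{proof}

\section{The separator series}\label{sec:series}

We treat two cases at once. In the {\sl full case} we work in $\Aut^0(A_\G)$. In the {\sl pure case} we work in $\PAut(A_\G)$, no vertex is regarded as free, and transvections and inversions are ignored.

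\begin{defi}[Elementary automorphisms and levels]
Let $v$ be a vertex and $K$ a component of $\G-\st(v)$. An {\sl elementary automorphism} with {\sl multiplier} $v$ and {\sl support} $K$ is the conjugation of $K$ by $v^{\pm1}$ or, if $K=\{x\}$, a transvection $x\mapsto xv^{\pm1}$ or $x\mapsto v^{\pm1}x$. Its {\sl level} is the set $\partial K$ of vertices outside $K$ that have a neighbour in $K$. We also regard the inversion of a free vertex $x$ as elementary, with level $\lk(x)$.
\end{defi}

Every level is a separator. Indeed $v\in(\partial K)^\perp$, and both $K$ and the component of $v$ are full components of $\G-\partial K$.

\begin{defi}[The groups $N_\La^+$, $N_\La$ and $J_\La$]
Let $\La$ be a separator. The group $N_\La^+$ consists of the automorphisms of $A_\G$ that
\begin{itemize}
\item fix $\La$ pointwise and preserve $A_{\La^\perp}$, and
\item act as the conjugation by some $g_K\in A_{\La^\perp}$ on every component $K$ of $\G-\La$, except for the full components consisting of a single free vertex.
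\end{itemize}
Let $N_\La\leq N^+_\La$ be the subgroup that fixes the non-full components pointwise. Let $J_\La\trianglelefteq N_\La$ consist of the automorphisms that conjugate all the full components by one element of $A_{\La^\perp}$.
\end{defi}

The elementary automorphisms of level $\La$ lie in $N_\La$. We use the numbers $k,r,l$ of the introduction, and we call the $l$ full components disjoint from $\La^\perp$ the {\sl legs}. If $k+r=1$, then $k=1$ and $l\geq1$.

\begin{lem}\label{lem:N}
The group $N_\La^+$ lies in the subgroup generated by $\Inn(A_\G)$ and the elementary automorphisms whose level is contained in $\La$. If (II) holds, there is an exact sequence
$$1\to A_{\La^\perp}^{\,l}/Z(A_{\La^\perp})\to N_\La/J_\La\to\FR(A_{\Theta_1},\dots,A_{\Theta_k};r)\to1,$$
where the centre is embedded diagonally.
\end{lem}

\begin{proof}
Restriction maps $N_\La^+$ and $N_\La$ onto the group of automorphisms of $A_{\La^\perp}$ that are conjugations on each $A_{\Theta_i}$. This group is generated by the conjugations of one $A_{\Theta_i}$ by one vertex, and by the transvections and inversions of the $r$ free letters \cite[Theorem D]{DW}. The kernel of the restriction consists of conjugations of components by elements of $A_{\La^\perp}$.

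Conjugating a component $K$ by a vertex $v\in\La^\perp-K$ is elementary, of level $\partial K\subseteq\La$. If $v\in K$, it is the product of an inner automorphism and the conjugations of the other components by $v^{-1}$. This proves the first claim.

If an element of $N_\La$ is the identity on $A_{\La^\perp}$, then $g_{K_i}$ centralizes $A_{\Theta_i}$, so it lies in $Z(A_{\Theta_i})$. By (II), such an element centralizes $K_i$. Hence the kernel of the restriction on $N_\La$ is $A_{\La^\perp}^l$, acting on the legs. The group $J_\La$ maps onto $\Inn(A_{\La^\perp})$ and meets this kernel in the diagonal copy of the centre.
\end{proof}

\begin{defi}[Adapted automorphism]
An automorphism is {\sl $\La$-adapted} if it preserves $A_\La$, $A_{\La^\perp}$ and $A_{K\cup\La}$ for every component $K$ of $\G-\La$.
\end{defi}

A $\La$-adapted automorphism $\theta$ normalizes $N_\La^+$. Indeed, if $\varphi$ is the conjugation by $g_K$ on $A_{K\cup\La}$, then $\theta\varphi\theta^{-1}$ is the conjugation by $\theta(g_K)$ there.

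\begin{lem}\label{lem:cases}
Let $\La$ be a separator and $\varphi$ an elementary automorphism of level $\La'\neq\La$. Then $\varphi=\iota\nu\theta$, where $\iota$ is inner, $\nu$ is a product of elementary automorphisms whose supports are non-full components of $\G-\La$, and $\theta$ is $\La$-adapted. If $\La\not\subseteq\La'$, then $\theta$ can be chosen to fix $\La^\perp$ pointwise.
\end{lem}

\begin{proof}
The inversion of $x$ is adapted, and it fixes $\La^\perp$ unless $\La\subseteq\lk(x)$. So let $\varphi$ have multiplier $v$ and support $K$. If $v\in\La$, then $\varphi$ is adapted and fixes $\La^\perp\subseteq\st(v)$. From now on let $v$ lie in a component $K_0$ of $\G-\La$. The other components of $\G-\La$ are disjoint from $\st(v)$.

\smallskip\noindent\textbf{Case 1:} $K\cap\La=\emptyset$. Then either $K$ is a component of $\G-\La$, or $K\subseteq K_0$. In the first situation $K$ is not full, because $\partial K\neq\La$, and we take $\nu=\varphi$.

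In the second situation $\varphi$ preserves $A_\La$ and all the subgroups $A_{K'\cup\La}$. If $K$ is disjoint from $\La^\perp$, then $\varphi$ fixes $\La^\perp$. If $K$ meets $\La^\perp$, then $\La\subseteq\partial K\subseteq\lk(v)$, so $v\in\La^\perp$ and $\varphi$ preserves $A_{\La^\perp}$. Either way we take $\theta=\varphi$.

\smallskip\noindent\textbf{Case 2:} $K\cap\La\neq\emptyset$, so that $v\notin\La^\perp$. There is a full component other than $K_0$. It is connected, disjoint from $\st(v)$ and adjacent to every vertex of $\La$. So $K$ contains it, together with all of $\La-\st(v)$. In particular $K$ is not a single vertex, and $\varphi$ is a partial conjugation.

Hence $\varphi$ is the product of an inner automorphism and commuting partial conjugations by $v^{\pm1}$, supported on the other components of $\G-\st(v)$. These supports are disjoint from $\La$. Their levels lie in $\lk(v)$, so they do not contain $\La$. Now apply Case 1 to each factor.
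\end{proof}

List the separators as $\La_1,\dots,\La_q$ by non-decreasing cardinality. Let $U_j$ be the group generated by $\Inn(A_\G)$ and the elementary automorphisms of levels $\La_1,\dots,\La_j$.

\begin{prop}\label{prop:series}
Assume (II). Then $U_{j-1}\trianglelefteq U_j$ and $U_j/U_{j-1}\cong N_{\La_j}/J_{\La_j}$.
\end{prop}

\begin{proof}
Let $\varphi$ be elementary of level $\La_j$, and let $i<j$. Write $\varphi=\iota\nu\theta$ with respect to $\La_i$. The levels of the factors of $\nu$ are properly contained in $\La_i$, so $\iota\nu\in U_{j-1}$. The automorphism $\theta$ normalizes $N^+_{\La_i}$, which lies in $U_{j-1}$ by Lemma \ref{lem:N}. So $\varphi$ conjugates the generators of level $\La_i$ into $U_{j-1}$. This proves normality.

Put $\La=\La_j$. By Lemma \ref{lem:N} we have $U_j=U_{j-1}N_\La$. An element of $J_\La$ is the product of an inner automorphism and conjugations of non-full components, so $J_\La\leq U_{j-1}$. It remains to show that $N_\La\cap U_{j-1}\leq J_\La$.

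No earlier separator contains $\La$. By Lemma \ref{lem:cases}, every generator of $U_{j-1}$ has the following property: after composing with an inner automorphism, it fixes $\La^\perp$ pointwise and preserves $A_{K\cup\La}$ for every full component $K$. This property passes to products and inverses.

Let $\varphi\in N_\La\cap U_{j-1}$, and let the inner automorphism just mentioned be the conjugation by $h$. Let $\pi\colon A_\G\to A_{\La^\perp}$ be the retraction and put $g=\pi(h)^{-1}$. Applying $\pi$, we see that $\varphi$ is the conjugation by $g$ on $A_{\La^\perp}$. As in Lemma \ref{lem:N}, condition (II) implies that it is also the conjugation by $g$ on every $K_i$.

If $K$ is a leg, then $hg_K$ normalizes $A_{K\cup\La}$. The normalizer of a special subgroup $A_\Delta$ is $A_\Delta\times A_{\Delta^\perp}$ \cite{CCV}, and $(K\cup\La)^\perp=\emptyset$. So $hg_K\in A_{K\cup\La}$, and applying $\pi$ gives $g_K=g$. Hence $\varphi\in J_\La$.
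\end{proof}

In the pure case $U_q=\PAut(A_\G)$, because partial conjugations generate this group \cite{La}. In the full case there is one more step. Let $W\leq\Aut^0(A_\G)$ be the product of the groups $\GL_{|C|}(\Z)=\Aut(A_C)$, where $C$ ranges over the twin classes of non-free vertices.

\begin{lem}\label{lem:top}
In the full case, the elements of $W$ are $\La$-adapted for every separator $\La$. If (I) holds, then $\Aut^0(A_\G)=U_q\rtimes W$.
\end{lem}

\begin{proof}
A twin of a vertex of $\La$ has neighbours in two different components of $\G-\La$, or lies in one and has a neighbour in another, unless it belongs to $\La$. Both options are impossible, so $\La$ is a union of twin classes. Then so are $\La^\perp$ and the components of $\G-\La$. Hence $W$ is adapted, and it normalizes $U_q$ by Lemma \ref{lem:N}.

A vertex with a twin other than itself is not free. By (I), every transvection between adjacent vertices takes place inside a twin class. So $U_q$ and $W$ generate $\Aut^0(A_\G)$. They intersect trivially, because $U_q$ fixes the classes of the non-free vertices in $H_1(A_\G)$, and $W$ acts faithfully on their span.
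\end{proof}

\section{Computing $P(\Out(A_\G))$ and $P(\POut(A_\G))$}\label{sec:main}

\subsection{The acyclic cases}

Suppose that $\Out^0(A_\G)$, or $\POut(A_\G)$, preserves a special subgroup $A_\Delta$ up to conjugacy. Then there is a restriction homomorphism to $\Out(A_\Delta)$. Its kernel is a relative automorphism group in the sense of Day and Wade, and these groups are of type VF \cite[Theorem E and Section 5]{DW}. So Lemma \ref{lem:acyclic} applies as soon as the image has an infinite finitely generated abelian normal subgroup. It also applies to $\Aut^0(A_\G)$ and $\PAut(A_\G)$, since $\Inn(A_\G)$ is of type $\FP_\infty$.

\begin{prop}\label{prop:acyclic}
If (I) or (II) fails, then $\Out^0(A_\G)$ and $\Aut^0(A_\G)$ have $P=0$. If (II) fails, then $\POut(A_\G)$ and $\PAut(A_\G)$ have $P=0$.
\end{prop}

\begin{proof}
Suppose first that $\st(v)\subsetneq\st(u)$, and let $\Delta=\{x\mid\lk(v)\subseteq\st(x)\}$. Inversions and transvections preserve $A_\Delta$. If $w\notin\Delta$, choose $y\in\lk(v)-\st(w)$. Then $\Delta\subseteq\st(y)$, so $\Delta-\st(w)$ lies in one component of $\G-\st(w)$. Hence partial conjugations also preserve $A_\Delta$ up to conjugacy.

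The vertices of $\Delta'=\{x\mid\st(v)\subsetneq\st(x)\}$ are central in $A_\Delta$. If there is a transvection $x\mapsto xx'$ with $x\in\Delta'$, then $x'\in\Delta$ is adjacent to $x$, so $\st(x)\subseteq\st(x')$ and $x'\in\Delta'$. Thus the image of $\Out^0(A_\G)$ preserves $A_{\Delta'}$.

It therefore normalizes the free abelian group of maps $a\mapsto a\lambda(a)$, where $\lambda\colon A_\Delta\to A_{\Delta'}$ is a homomorphism that kills $\Delta'$. This group embeds in $\Out(A_\Delta)$. Its intersection with the image is infinite, since it contains $v\mapsto vu$.

\smallskip
Now suppose that (II) fails for a separator $\La$, a full component $K$ and a vertex $v\in\Theta_K$. In the full case we may assume (I). Let $\Delta$ be the union of $\La$ and the full components. By Lemmas \ref{lem:cases} and \ref{lem:top}, up to an inner automorphism, every generator restricts to $A_\Delta$ as an element of $N_\La$ or as a $\La$-adapted automorphism.

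For $a\in Z(A_{\Theta_K})$, let $\tau_a\in N_\La$ be the conjugation of $K$ by $a$. It is the identity on $A_{\La^\perp}$, and so it commutes with $N_\La$. An adapted automorphism $\theta$ preserves $A_{\Theta_K}=A_{\La^\perp}\cap A_{K\cup\La}$, and $\theta\tau_a\theta^{-1}=\tau_{\theta(a)}$. Hence the $\tau_a$ form a finitely generated abelian normal subgroup of the image.

Finally, $\tau_v$ conjugates the non-empty set $K-\st(v)$ and fixes another full component, which is disjoint from $\st(v)$. So it has infinite order in $\Out(A_\Delta)$.
\end{proof}

\subsection{The product formula}

\begin{proof}[Proof of Theorems A and B]
By Proposition \ref{prop:acyclic} we may assume (II), and also (I) in the full case. By Proposition \ref{prop:series} and Lemmas \ref{lem:N} and \ref{lem:top}, the outer group has a subnormal series with the following factors:
\begin{itemize}
\item for each separator with $k+r\geq2$, the RAAG $A_{\La^\perp}^l$ and the group $\FR(A_{\Theta_1},\dots,A_{\Theta_k};r)$;
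\item for each separator with $k+r=1$, the RAAG $A_{\La^\perp}^l/Z(A_{\La^\perp})\cong A_{\La^\perp}^{l-1}\times\overline{A_{\La^\perp}}$;
\item in the full case, the group $W$.
\end{itemize}

All these factors are multiplicative, by Lemma \ref{lem:raag}, Proposition \ref{prop:FR} and Lemma \ref{lem:ext} respectively. The terms of the series are residually finite and of type $\FP_\infty$. So, by induction along the series, the polynomial of the outer group is the product of the polynomials of the factors. Starting the series at $\Inn(A_\G)\cong\overline{A_\G}$ gives the statements for $\Aut^0(A_\G)$ and $\PAut(A_\G)$. This proves Theorem A.

In the pure case $r=0$ and $m(\La)=k+l$. So the case $r=0$ of Theorem C gives Theorem B.
\end{proof}

\begin{nota}
The McCullough-Miller complex of \cite{AM} has a strict fundamental domain, which is the cone on the Whitehead poset with its minimum removed. All the stabilizers away from the cone point are non-trivial and free abelian. As in Lemma \ref{lem:raag}, the coefficient of $z^i$ in $P(\POut(A_\G))$ is the $(i-1)$-st reduced Betti number of that poset. So Theorem B also computes the rational homology of the poset.
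\end{nota}

\begin{ej}
Let $\G$ consist of an edge and three isolated vertices. The only separator is $\emptyset$, and it has four full components. Since $P(A_\G)=3z$, Theorem B gives $P(\POut(A_\G))=9z^2$. The ordinary Betti numbers of this group are $1,10,27,10,1$ \cite{Ar}, and their alternating sum is indeed $9$.
\end{ej}

\begin{ej}\label{ej:pent}
Let $\G$ consist of two pentagons and an isolated vertex. Conditions (I) and (II) hold, and only the isolated vertex is free. The ten other vertices contribute $2^{-10}$. Each of their links is a separator with $k=l=1$, $r=0$ and $P_\La=1$.

The remaining separator is $\emptyset$, with $k=2$, $r=1$ and $l=0$. Write $p_i=P(A_{\Theta_i})$. Patterns with a white vertex of valence one contribute zero (Appendix \ref{app}), and the others are listed below, for $i=1,2$.

\begin{center}
\begin{tabular}{|l|c|c|}
\hline
\textbf{White vertices} & $|\Aut\,\Pi|$ & \textbf{Contribution}\\
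\hline
one with $g_y=1$, joined to $1$ and $2$ & 1 & $z^2/2$\\
one of valence three, joined twice to $i$ & 2 & $zp_i$\\
two, each joined to $1$ and $2$ & 2 & $p_1p_2/2$\\
one joined to $1$ and $2$, and one joined twice to $i$ & 2 & $p_i^2/2$\\
\hline
\end{tabular}
\end{center}

Since $p_1=p_2=z^2$, we obtain
$$P(\Out^0(A_\G))=2^{-11}\,(z^6+4z^7+3z^8).$$
So $\Out(A_\G)$ has Euler characteristic zero and three non-zero $\ell^2$-Betti numbers.
\end{ej}

\appendix

\section{Computing the $\beta_{g,s}$}\label{app}

The proof of Proposition \ref{prop:FR} shows that $(-1)^s\beta_{g,s}$ is the equivariant Euler characteristic of $B_{g,s}$. Hence
$$\beta_{g,s}=\sum_Y\frac1{|\Aut\,Y|}\sum_F(-1)^{s+|F|}.$$
Here $Y$ ranges over the finitely many connected graphs of rank $g$ with $s$ labelled leaves and all other vertices of valence at least three. Automorphisms fix the leaves, and $F$ ranges over the forests of $Y$ that contain no path between two leaves.

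For $s=1$, adding or removing the hair is a sign-reversing involution on the forests, so $\beta_{g,1}=0$. For $g=0$ we have $\beta_{0,s}=(s-1)^{s-2}$ \cite{McCM}.

For $(g,s)=(1,2)$ there are three graphs. A circle with hairs at two different points contributes $(1-4+5)/2$. A loop with both hairs at its vertex contributes $(1-2)/2$. The graph in which the loop is attached by a separating edge contributes $0$. So $\beta_{1,2}=1/2$.

\end{document}
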